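# An open set of diffeomorphisms in which infinitely many attractors are Kolmogorov typical

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $m\ge3$ we construct an open set $\mathcal U$ of diffeomorphisms with the following property. A generic $C^\infty$ family with values in $\mathcal U$, with any number of parameters, has infinitely many sinks and infinitely many attracting invariant circles at every parameter value. In fact every map of such a family has $(m-1)$-dimensional universal dynamics. The families with values in $\mathcal U$ form a Berger domain of every codimension $c\le m/2$, and this range is optimal. The same holds in finite smoothness.

## 1. Introduction

Let $M$ be a closed manifold of dimension $m\ge3$ and let $I=[-1,1]^k$. For $1\le d\le r\le\infty$, a family $(f_a)_{a\in I}$ of diffeomorphisms is $C^{d,r}$ if the derivatives $\partial_a^i\partial_x^jf$ with $i\le d$ and $i+j\le r$ are continuous. These families form a Baire space, in which the *smooth* families ($d=r=\infty$) are dense.

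Following [BR2], an open set of families is a *Berger domain of codimension $c$* if a dense subset of its families has the following property. The cube $I$ is covered by relatively open sets, over each of which a saddle has a homoclinic point that is $C^d$ in $a$ and satisfies $\dim(TW^u\cap TW^s)=c$.

### Previous results

Newhouse [N] showed that infinitely many sinks coexist for locally generic diffeomorphisms. For families, the best known results are the following.

* Berger [B1, B2] constructed, for $d<\infty$, open sets of $C^{d,r}$ families in which a generic family has infinitely many sinks at every parameter.
* Barrientos and Raibekas [BR2] constructed Berger domains of codimension $c$ when $m>c^2+c$ and $0<d<r-1$. They also obtained the analogue of Berger's theorem for attracting invariant circles. Barrientos and Rojas [BRo] obtained Hénon-like attractors at almost every parameter, for $3\le d<r-1$.

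In these results $d$ is finite, and the open set consists of special families designed for the given $d$ and $k$. Two further results concern general families, with weaker conclusions.

* Berger, Crovisier and Pujals [BCP] found open sets of local diffeomorphisms of surfaces in which a generic one-parameter $C^r$ family, $2\le r<\infty$, has infinitely many sinks for an open dense set of parameters. They leave open whether one can get a set of full measure ("Arnold prevalence"), and whether either property holds in the $C^\infty$ topology.
* Mints and Turaev [MT] allow $r=\infty$ and treat the whole sectionally dissipative Newhouse domain. They obtain a dense, rather than generic, set of families, with infinitely many sinks on some open set of parameters.

Without parameters, robust tangencies of every codimension $c\le m/2$ are known [BR1, As].

### The result

Let $\mathbb D$ be the closed unit ball of $\mathbb R^{m-1}$, let $\mathbb B=\mathbb D\times[-1,1]$, and let $g:\mathbb D\to\mathbb R^{m-1}$ be smooth. A diffeomorphism $f$ *$(l,\varepsilon)$-realizes* $g$ at a fixed point $Q$ if there are $T\ge1$ and a smooth embedding $\psi:\mathbb R^m\to M$ such that:

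* $\psi(\mathbb B)$ lies in the punctured open $\varepsilon$-neighbourhood of $Q$ and is disjoint from its first $T-1$ iterates;
* $\psi^{-1}f^T\psi$ is defined on $\mathbb B$, and its $C^l$ distance from $(X,Z)\mapsto(g(X),0)$ is less than $\varepsilon$.

A $C^r$ diffeomorphism is *$(m-1)$-universal* at $Q$ if this holds for every orientation-preserving embedding $g$, every finite $l\le r$ and every $\varepsilon>0$. This is a variant of the notions in [BD2, Tu, MT].

**Theorem.** *There is a nonempty open set $\mathcal U\subset\mathrm{Diff}^3(M)$ with the following properties. Let $k\ge1$ and $1\le d\le r\le\infty$, with $r\ge3$. Let $\mathscr U$ be the set of all $k$-parameter $C^{d,r}$ families with values in $\mathcal U$.*

**(A)** *$\mathscr U$ is a Berger domain of codimension $c$ for every $1\le c\le m/2$.*

**(B)** *For a generic family in $\mathscr U$ and every $a\in I$, the map $f_a$ is $(m-1)$-universal at a saddle.*

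**(C)** *For every $0\le j\le m-2$ and every finite $l\le r$, each of these maps $f_a$ has infinitely many normally hyperbolic attracting periodic $C^l$ tori of dimension $j$, with pairwise disjoint orbits. In particular it has infinitely many sinks and infinitely many attracting circles.*

Four things are new.

1. The open set consists of *diffeomorphisms*, and nothing is assumed about the dependence on the parameter. This proves the local Arnold prevalence asked about in [BCP], for diffeomorphisms in dimension at least three.
2. The case $d=r=\infty$ is included.
3. The condition $m>c^2+c$ becomes $m\ge\max(3,2c)$. The inequality $m\ge 2c$ is necessary, since $c\le\min(\dim W^u,\dim W^s)$.
4. Sinks and circles are replaced by universal dynamics, at every parameter.

We make no claim about surfaces, analytic families, or arbitrary Newhouse domains.

### Method

The main step is Proposition 5, which gives heteroclinic connections that split to arbitrarily high order in $a$. We use a blender [BD1] and, like Berger, its action on jets with respect to the parameter. Berger's parablender has a separate control for each coefficient of the jet, so it works only up to a fixed order. We control just the 2-jet in the central variable and the 1-jet in the parameter. After rescaling, all higher jets then follow a Riccati equation, and this equation is controllable at every order.

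Several other ideas have antecedents. Negative multipliers are used in [BCP], control of central nonlinearity in [AST], and lifts to Grassmann bundles in [BR1]. Lemma 3 is a counting argument in the style of [Ts]. Eigendirections are permuted as in [BDP]. Sections 6 and 7 follow the approach of [GST, Tu] and the Lie algebra method of [AL].

The proofs use only standard tools, chiefly the stable manifold theorem and the inclination lemma with parameters. To prove density in $\mathscr U$, it suffices to approximate smooth families by smooth families in the $C^D$ norm on $I\times M$, for arbitrary $D$.

## 2. The open set

### 2.1. Letters

Let $\mathcal B_\theta$ be the set of polynomials $g_0+g_1v+g_2v^2$ with $|g_0|,|g_1-1|,|g_2|\le\theta$. Let $\mathcal K$ be the set of those with $|g_0|\le\frac23$, $\frac14\le g_1\le4$ and $|g_2|\le2$.

We use finitely many *letters* $i$, each with a smooth diffeomorphism $h_i$ of $\mathbb R$.

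* Letters $\pm$, with $h_\pm(y)=\frac95(y\mp\frac14)$. If $|y|\le\frac12$, one of the values $h_\pm(y)$ lies in $[-0.45,0.45]$.
* Letters $\mathsf p,\mathsf r,\mathsf e,\mathsf e'$, with $h(y)=y/2$ for $|y|\le\frac34$ and $h(y)=2y$ for $|y|\ge1$.
* A letter $\mathsf q$, with $h(y)=2y$.
* The *flip*, with $h(y)=-y$ for $|y|\le\frac34$ and $h(y)=-2y$ for $|y|\ge1$.
* *Restoring letters*, with $h_i(y)=2y$ for $|y|\ge1$. We require that for each $G\in\mathcal K$ the 2-jet at $0$ of some $h_i\circ G$ lies in $\mathcal B_{1/8}$.

To obtain the restoring letters, extend the local inverse of each $G\in\mathcal K$ to such a diffeomorphism and use compactness of $\mathcal K$. Every letter satisfies $h_i^{-1}[-3,3]\subset(-2,2)$.

### 2.2. The model

Fix $1\le u\le m-2$, put $u'=m-u-1$, and use coordinates $(x,y,z)\in\mathbb R^u\times\mathbb R\times\mathbb R^{u'}$. Let $A,A'$ be diagonal matrices of sizes $u,u'$ with positive, strictly decreasing entries, and with $A^{-1}$ and $A'$ very small. If $u=m-2$, take $A'=(2\det A)^{-3/2}$. Put $A_i'=A'$, except that for the flip we change the sign of one entry.

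Choose $x_i$ so that the *windows* $x_i+A^{-1}[-2,2]^u$ are disjoint subsets of $(-1,1)^u$. Choose $z_i$ so that the windows $z_i+A'[-2,2]^{u'}$ are disjoint subsets of $(-1,1)^{u'}$. On the box
$$V_i=(x_i+A^{-1}[-2,2]^u)\times[-4,4]\times[-2,2]^{u'}$$
the model is
$$(x,y,z)\mapsto\big(A(x-x_i),\ h_i(y),\ A_i'z+z_i\big).$$
It has saddles $P=(x_P,0,z_P)\in V_{\mathsf p}$ and $Q=(x_Q,0,z_Q)\in V_{\mathsf q}$, of unstable dimensions $u$ and $u+1$.

For $1\le j<m$ choose distinct points $x_j'\in(-1,1)^u$ and distinct points $z_j'\in(-1,1)^{u'}$ outside the windows. Then $q_j=(x_j',0,z_Q)\in W^u(Q)$ and $p_j=(x_P,0,z_j')\in W^s(P)$. Near $q_j$ the model is $q_j+\xi\mapsto p_j+\bar\xi$, where
$$\bar\xi_j=-\xi_{j+1}+\xi_j\xi_*,\qquad \bar\xi_{j+1}=\xi_j,\qquad \bar\xi_i=\xi_i\quad(i\ne j,j+1).\tag{1}$$
Here $*=u$ if $j=u$, and $*=u+1$ otherwise.

These maps are orientation-preserving embeddings of disjoint discs with disjoint images. By the disc theorem they extend to a compactly supported diffeomorphism of $\mathbb R^m$. Place the models for $u=1,\dots,m-2$ in disjoint charts of $M$ and extend by the identity. The set $\mathcal U$ will be a small $C^3$ neighbourhood of this diffeomorphism. We work in one chart at a time.

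For $f\in\mathcal U$ the saddles $P,Q$ have simple positive eigenvalues. On the boxes $V_i$, the derivative strictly preserves each cone $\mathcal C_j=\{|\xi_{>j}|\le|\xi_{\le j}|\}$, $1\le j<m$.

### 2.3. Strips

A *strip* is a smooth map
$$\Gamma=(\sigma,\Theta):[-1,1]^u\times[-3,3]\to[-1,1]^{u'}\times\mathrm{Hom}(\mathbb R^u,\mathbb R^{1+u'})$$
such that the graphs of the linear maps $\Theta$ form an integrable field of $u$-planes tangent to the manifold $z=\sigma(x,y)$. We identify $\Gamma$ with this foliated manifold. It is *flat* if $\Theta$, $D\Gamma$ and $D^2\Gamma$ are bounded by a small constant $\eta$.

The *label* of a graph over $x\in[-1,1]^u$ is its $y$-coordinate at $x=0$. In a flat strip, each $v\in[-2,2]$ is the label of exactly one leaf, and this leaf is such a graph.

Put $\zeta=(z,\Theta)$. Write the action of $f$ on $u$-planes as $(x,y,\zeta)\mapsto(U,Z)$, where $U$ is the new $(x,y)$ and $Z$ the new $\zeta$. Fix a small $\delta>0$, depending only on the maps $h_i$.

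**Lemma 1.** *One can choose $A,A'$, $\eta$, $L\ge2$ and $\mathcal U$ so that the following holds for every smooth $f\in\mathcal U$, flat strip $\Gamma$ and letter $i$.*

*(a) The part of $f(\Gamma\cap V_i)$ over $[-1,1]^u\times[-3,3]$ is a flat strip $\Gamma'$. Thus $\Gamma'\circ B=Z(\cdot,\Gamma)$, where $B=U(\cdot,\Gamma)$.*

*(b) The preimage of the leaf $v\in[-2,2]$ of $\Gamma'$ lies in a leaf $K(v)\in(-2,2)$ of $\Gamma$. The map $K$ is $\delta$-close to $h_i^{-1}$ in $C^2[-2,2]$, and $H=K^{-1}$ is $\delta$-close to $h_i$ in $C^2[-\frac34,\frac34]$.*

*(c) We have $\|DB^{-1}\|\le L-1$, and $\mathcal N=\partial_\zeta Z-D\Gamma'\,\partial_\zeta U$ has norm at most $\frac12L^{-2}$. Along leaves, $f^{-1}$ contracts the $x$-coordinate by a factor at most $\frac12$.*

*(d) For $j\ge1$, the pieces of $W^u(P)$ with past itineraries $\cdots\mathsf{pp}\,\mathsf r^j\mathsf e$ and $\cdots\mathsf{pp}\,\mathsf r^j\mathsf e'$ are graphs over $[-1,1]^u$. Their $y$-coordinates and their derivatives of orders $1,2,3$ are bounded by $\eta$.*

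*Proof.* For the model, $\partial_\zeta U=0$ and
$$B^{-1}(x,y)=(x_i+A^{-1}x,\ h_i^{-1}(y)),\qquad Z=\big(A_i'z+z_i,\ \mathrm{diag}(h_i'(y),A_i')\,\Theta A^{-1}\big).$$
So $L$ can be chosen in terms of the $h_i$ alone. Apart from the constant $z_i$, the map $Z$ is linear in $\zeta$, and its coefficients tend to zero in $C^2$ with $A^{-1}$ and $A'$. Fix these matrices so that (c) holds strictly and the flatness bounds are halved.

The leaves are the graphs $y=Y(x,v)$ with $\partial_xY=\Theta^y(x,Y)$ and $Y(0,v)=v$. Hence $Y-v=O(\eta)$ in $C^2$. For the model $H(v)=h_i(Y(x_i,v))$, which gives (b) for small $\eta$.

For nearby $f$, the map $B$ is close to the model embedding, uniformly in $\Gamma$. The 2-jet of $\Gamma'$ at a point is a continuous function of the 2-jet of $\Gamma$ and the 3-jet of $f$ at the preimage. The 2-jets of flat strips range over a compact set. So (a) and (c) persist in a $C^3$ neighbourhood of the model, and so does (b), by the implicit function theorem.

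The same argument proves (d), because for the model the graph transforms of $\mathsf p,\mathsf r,\mathsf e,\mathsf e'$ halve the stated bounds. ∎

We call the graphs in (d) *$\mathsf e$-discs* and *$\mathsf e'$-discs*. They are pairwise disjoint, since their itineraries differ. The translates of any one of them in the $y$-direction form a flat strip, its *translation strip*.

Let $\Sigma$ be the local stable manifold of $Q$. It is a graph over $z\in[-1,1]^{u'}$ close to $\{x=x_Q,\,y=0\}$. It meets every flat strip transversally in one point.

From now on $f=(f_a)$ is a smooth family in $\mathcal U$. Discs and strips depend smoothly on $a$, and constants may depend on $f$.

**Translating discs.** Let $\Delta^1,\dots,\Delta^N$ be $\mathsf e$-discs. Choose cutoff functions $\varphi_j(a,p)$ equal to $1$ near $\Delta^j_a$, with disjoint supports in $\{p\in f_a(\operatorname{int}V_{\mathsf e})\}$. Given small functions $W_j(a)$, compose $f_a$ on the left with
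$$p\mapsto p+\sum_j\varphi_j(a,p)\,(0,W_j(a),0).$$
This changes $f$ only on $V_{\mathsf e}$, by $O(\max\|W_j\|_{C^D})$ in $C^D$, and translates $\Delta^j_a$ by $W_j(a)$. The same applies to $\mathsf e'$-discs.

## 3. Dependence on the parameter

Fix a smooth family $\Gamma_0$ of flat strips. A word gives strips $\Gamma_t$ and maps $K_t(v,a)$ from the labels of $\Gamma_{t+1}$ to those of $\Gamma_t$. Let $H_t=K_t^{-1}$. Compositions and inverses are always taken in $v$, with the parameter fixed.

A sequence of labels $v_t=K_t(v_{t+1},a)$ is *$C$-tame* if
$$|\partial_v(K_{t'}\circ\dots\circ K_{t-1})(v_t,a)|\le C\qquad\text{for all }t'<t.$$

**Lemma 2.** *(a) The maps $\Gamma_t,K_t,H_t$ are bounded in $C^2$, jointly with $a$, independently of the word and of $t$.*

*(b) Along a $C$-tame sequence, the derivatives of order at most $l$ of $\Gamma_t$ on the leaf $v_t$, and of $K_t$ at $(v_{t+1},a)$, are bounded in terms of $f,\Gamma_0,C,l$ only. Derivatives in $a$ are included.*

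*Proof.* Regard $B_t$ as a map of $(x,y,a)$ that preserves $a$. Differentiating $\Gamma_{t+1}\circ B_t=Z(\cdot,\Gamma_t)$ in $a$ gives $\partial_a\Gamma_{t+1}=\mathcal N_t\,\partial_a\Gamma_t+O(1)$. So $\partial_a\Gamma_t$ is bounded. In a norm giving a large weight to $a$, the triangular matrix $DB_t^{-1}$ then has norm at most $L$.

Differentiating $l\ge2$ times gives, at corresponding points,
$$D^l\Gamma_{t+1}=\mathcal N_t\,D^l\Gamma_t\circ(DB_t^{-1})^{\otimes l}+\mathcal R_t.\tag{2}$$
The remainder $\mathcal R_t$ is bounded in terms of $f$ and the derivatives of $\Gamma_t,\Gamma_{t+1}$ of order less than $l$. For $l=2$ the linear part of (2) has norm at most $\frac12$, so $D^2\Gamma_t$ is bounded.

Bounds for the derivatives of $\Gamma_t$ along a leaf give bounds for those of $Y$, through its differential equation. They therefore give bounds for $K_t(v,a)$, which is the label of the leaf through $B_t^{-1}(0,v,a)$. Since $|\partial_vK_t|$ is bounded below, they give bounds for $H_t$ too. This proves (a).

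In the coordinates $(x,v,a)$, the map $B_t^{-1}$ has the form $(X_t(x,v,a),K_t(v,a),a)$. Its first derivatives are bounded and $\|\partial_xX_t\|\le\frac12$. Along a tame sequence of leaves, a composition of $j$ such maps therefore has derivative $O(j)$. Now iterate (2). Since $\sum 2^{-j}j^l<\infty$, part (b) follows by induction on $l$. ∎

Call $f$ *nondegenerate* if the following holds for every $a\in I$, unit vector $\tau\in\mathbb R^k$ and $C>0$. There are an $\mathsf e$-disc and a word in the letters $\pm$ such that the labels $y_0,\dots,y_p$ of the disc and its successive images satisfy
$$y_0(a),\dots,y_p(a)\in(-\tfrac12,\tfrac12),\qquad|\partial_\tau y_p(a)|>C.\tag{3}$$

**Lemma 3.** *Every smooth family in $\mathcal U$ is a $C^\infty$ limit of nondegenerate families.*

*Proof.* Choose $N$ with $(18/25)^N(5/3)^{2k}<1$. Take $N$ distinct $\mathsf e$-discs, with labels $y^j(a)$, and translate them by small affine functions $\theta_j(a)$. The branches $\pm$ do not change. We show that almost every $\theta=(\theta_1,\dots,\theta_N)$ gives a nondegenerate family.

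For a word $\omega$ of length $p$ in the letters $\pm$, let $K^j_\omega=K_0\circ\dots\circ K_{p-1}$, starting from the translation strip of the $j$-th disc. Each factor contracts by at most $\lambda=0.58$. By Lemma 2(a) and the chain rule, $K^j_\omega$ is bounded in $C^2$, and
$$|\partial_vK^j_\omega|\le\lambda^p,\qquad\partial_a\partial_vK^j_\omega=O(p\lambda^p).$$
Put $F^j_\omega(a)=y^j(a)+\theta_j(a)-K^j_\omega(0,a)$ and $\varepsilon_p=(3/5)^p$.

Suppose nondegeneracy fails at $(a,\tau,C)$. For each $j$ and $p$, choose a word $\omega^j$ of length $p$ that keeps the labels at $a$ in $(-\frac12,\frac12)$. Then $|\partial_\tau y_p(a)|\le C$, and $y^j+\theta_j=K^j_{\omega^j}(y_p(\cdot),\cdot)$ near $a$. So for all large $p$,
$$|F^j_{\omega^j}(a)|+|\partial_\tau F^j_{\omega^j}(a)|\le\varepsilon_p\qquad(1\le j\le N).\tag{4}$$

Let $\mathcal E_p$ be the set of $\theta$ for which (4) holds for some $a,\tau$ and some words of length $p$. At the cost of a constant factor in (4), we may take $(a,\tau)$ in an $\varepsilon_p$-net with $O(\varepsilon_p^{-2k})$ points. For fixed $a,\tau,\omega^j$, the inequality confines $\theta_j$ to a set of measure $O(\varepsilon_p^2)$, because the linear maps $\theta_j\mapsto(\theta_j(a),\partial_\tau\theta_j)$ are uniformly surjective. Hence
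$$\operatorname{Leb}\mathcal E_p=O\big(\varepsilon_p^{-2k}(2^p\varepsilon_p^2)^N\big)\longrightarrow0.$$
A degenerate $\theta$ lies in $\mathcal E_p$ for all large $p$, so such $\theta$ form a null set. ∎

**Lemma 4.** *Let $f$ be nondegenerate. There is $C_0$ with the following property. Take any strip obtained from $\Gamma_0$ by a word, any $a_0\in I$, any unit vector $\tau$ and any $G\in\mathcal B_{1/2}$. Then there is a word of length at most $C_0$, not containing $\mathsf e'$, whose forward label map $H$ from this strip is defined near $(G(0),a_0)$ and satisfies*
$$j_0^2\big(H(\cdot,a_0)\circ G\big)\in\mathcal B_{1/4},\qquad\partial_\tau H(G(0),a_0)\ge3.$$

*Proof.* Take $C$ large compared with the bounds in Lemma 2(a). By compactness, finitely many pairs, each consisting of an $\mathsf e$-disc and a word $\omega$, give (3) for all $(a_0,\tau)$, with a uniform margin. Choose the pair for $(a_0,\tau)$, and let the disc have itinerary $\cdots\mathsf{pp}\,\mathsf r^j\mathsf e$.

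Follow the leaf with constant label $G(0)$ along the word $\mathsf p^n\mathsf r^j\mathsf e\,\omega$. These leaves are uniformly bounded in $C^2$ as functions of $(x,a)$. By the inclination lemma, their images under $\mathsf p^n\mathsf r^j\mathsf e$ converge to the chosen disc, uniformly in $C^1$ in $(x,a)$. Fix $n$ large. After $\omega$, the label $y$ then satisfies $|y|<\frac12$ and $|\partial_\tau y|>C$ at $a_0$, and $\partial_\tau y$ has the same sign as in (3). The $v$-derivative of the label map of the word so far is less than $1$.

Append letters $\pm$, keeping the label in $[-\frac12,\frac12]$, until this derivative first reaches $[1,2]$. The number of letters needed is bounded. Each one replaces $\partial_\tau y$ by $\partial_vH_t\,\partial_\tau y+O(1)$, with $\partial_vH_t>\frac32$. So the sign of $\partial_\tau y$ and the inequality $|\partial_\tau y|>C$ are preserved.

The resulting label map $\tilde H$ satisfies
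$$\frac{\tilde H''}{\tilde H'}=\sum_t\frac{H_t''}{H_t'}\,(H_{t-1}\circ\dots\circ H_0)'=O(\delta),$$
with an absolute constant. Indeed each factor is $\delta$-close to an affine map, and the derivatives of the partial compositions decrease geometrically from both ends of the word.

If the sign in (3) is negative, do the same after an initial flip, and add a flip at the end. The first flip does not affect the argument above. The second makes $\partial_\tau y$ large and positive.

In both cases the label map has derivative in $[1-O(\delta),2+O(\delta)]$, second derivative $O(\delta)$, and value of modulus at most $\frac12+\delta$. So the 2-jet of its composition with $G$ lies in $\mathcal K$. A restoring letter brings this jet into $\mathcal B_{1/4}$. It multiplies $\partial_\tau y$ by a positive factor that is bounded below, and adds a bounded term. Thus the final derivative is at least $3$ if $C$ is large. ∎

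## 4. Steering jets of every order

**Proposition 5.** *Let $f$ be nondegenerate, let $\Delta$ be an $\mathsf e'$-disc, and let $D\ge2$. There are $C,\rho_0>0$ with the following property. For every $a_0\in I$ and $0<\rho\le\rho_0$, there are a finite word without $\mathsf e'$, a smooth function $W:I\to\mathbb R$ and a smooth family $p(a)\in\Delta_a$ such that:*

* *the orbit of $p(a)+(0,W(a),0)$ follows the word and then lands in $\Sigma_a$;*
* *$|\partial_a^lW(a)|\le C\rho^{D+1-l}$ for $0\le l\le D$ and $|a-a_0|_\infty\le\rho$.*

*Proof.* Let $\Gamma_0$ be the translation strip of $\Delta$. We first build an infinite word. Let $y_t(a)$ denote the label of the $t$-th image of $\Delta$, a germ at $a_0$. All constants below are independent of $a_0$.

**Step 1: prescribing the terms of low weight.** Put $\alpha=a-a_0$. Give $v$ weight $1$ and each $\alpha_i$ weight $2$. Write $\equiv$ for equality of Taylor series at $(v,\alpha)=0$ up to weight $2$. For a large integer $n$, the *moves* are the maps
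$$E(v,\alpha)=v\pm\alpha_i,\qquad E(v,\alpha)=v\pm v^2/10,\qquad E(v,\alpha)=(1+1/n)v.$$

We claim that there is $R\ge2$ such that, for $n\ge R$, any successively chosen moves $E_0,E_1,\dots$ can be realized in the following sense. There are consecutive words of length at most $C_0$, called *blocks*, with label maps $H^j$, and there are charts
$$\tilde G_j(v,\alpha)=G_j(v)+G_j'(0)\langle\beta_j,\alpha\rangle,\qquad G_j\in\mathcal B_{1/2},\quad|\beta_j|\le R,$$
such that
$$\Phi_j:=\tilde G_{j+1}^{-1}\circ H^j\circ\tilde G_j\equiv E_j.\tag{5}$$

Start with $G_0=y_0(a_0)+v$ and $\beta_0=0$. Given $G_j$ and $\beta_j$, take the block from Lemma 4 with $\tau=-\beta_j/|\beta_j|$, or with any $\tau$ if $\beta_j=0$. Let $G_{j+1}$ be the 2-jet in $v$ of $H^j\circ G_j\circ E_j^{-1}$ at $\alpha=0$. It lies in $\mathcal B_{1/2}$. Then (5) holds if we put
$$\beta_{j+1}=\partial_vE_j(0)\,\beta_j-\nabla_\alpha E_j+\frac{\nabla_aH^j(G_j(0),a_0)}{G_{j+1}'(0)}.$$

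If $|\beta_j|\le R\le n$, the sum of the first two terms differs from $\beta_j$ by at most $1$. The last term is bounded, and its component along $\tau$ is at least $2$. So $\beta_{j+1}-\beta_j$ has component at least $1$ along $\tau$, and has norm at most a constant $C_1\ge1$ independent of $R$ and $n$. Therefore
$$|\beta_{j+1}|^2\le|\beta_j|^2-2|\beta_j|+C_1^2 .$$
The claim follows with $R=C_1^2+C_1$.

The blocks have bounded length and $\partial_vE_j(0)\ge1$. So the sequence $v_t^*=y_t(a_0)$ is tame, with a constant independent of $n$ and of the moves. By Lemma 2(b), the Taylor coefficients of $\Phi_j$ of degree at most $D$ are bounded **independently of $n$ and of the moves**.

**Step 2: keeping the $D$-jet bounded.** Let $\mathcal P$ be the space of polynomials in $s\in\mathbb R^k$ of degree at most $D$ without constant term. Products are truncated at degree $D$. Fix a norm on $\mathcal P$.

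Write the label $y_t$ at the start of block $j$ as $\tilde G_j(\chi_j(\alpha),\alpha)$. Then $\chi_j(0)=0$ and $\chi_{j+1}(\alpha)=\Phi_j(\chi_j(\alpha),\alpha)$. Let $\xi_j\in\mathcal P$ be the $D$-jet of
$$s\mapsto n\,\chi_j(s/n^2).$$
Then $\xi_0=O(1/n)$. Under this rescaling, a monomial of $\Phi_j$ of weight $w$ acquires the factor $n^{1-w}$. So (5) gives, uniformly for $\xi_j$ in any bounded set,
$$\xi_{j+1}=\xi_j+\tfrac1n\mathcal V_j(\xi_j)+O(n^{-2}).\tag{6}$$
According to the move, $\mathcal V_j(\xi)$ is $\pm s_i$, $\pm\xi^2/10$ or $\xi$.

Regard these expressions as vector fields on $\mathcal P$. For constant fields $p,p'\in\mathcal P$ we have
$$[p,\xi^2]=2p\xi,\qquad[p',p\xi]=pp'.$$
So the Lie algebra generated by $s_1,\dots,s_k$ and $\xi^2$ contains all constant fields. By the Chow–Rashevskii theorem, any point of $\mathcal P$ can be brought to $0$ by following finitely many integral curves of the fields $\pm s_i$ and $\pm\xi^2/10$. By compactness, finitely many such schedules suffice to bring each point of the closed unit ball into the ball of radius $1/10$, with trajectories in a fixed bounded set. After each schedule, follow the field $\xi$ for time $1$. The endpoint has norm less than $\frac12$.

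Equation (6) is Euler's scheme with step $1/n$. Fix $n$ large. Whenever $|\xi_j|\le1$, discretizing the appropriate schedule gives a *cycle* of $O(n)$ moves, after which again $|\xi|\le1$. Repeat such cycles forever.

For the resulting infinite word, the $D$-jets of $y_t$ at $a_0$ are bounded uniformly in $t$. Each cycle multiplies the $v$-derivative, read in the charts, by $(1+1/n)^n\ge2$. Hence there is $\vartheta<1$ such that, along $(v_t^*)$,
$$|\partial_v(K_{t'}\circ\dots\circ K_{t-1})|\le C\vartheta^{t-t'}.\tag{7}$$

**Step 3: landing in $\Sigma$.** Choose $q$ with $C\vartheta^q\le\frac14$. By Lemma 2(a), compositions of $q$ consecutive maps $K_t$ are uniformly $C^2$. Choose $\rho_1$ small, and then $\rho_0$ much smaller. For $|a-a_0|_\infty\le\rho_0$, such a composition sends the $\rho_1$-neighbourhood of $v^*_{t+q}$ into that of $v_t^*$, with derivative at most $\frac12$ in modulus. So (7) holds, with new constants, for these parameters and along every backward sequence of labels that starts within $\rho_1$ of some $v_T^*$.

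Stop the word at the end $T$ of a block. Append $q'$ letters $\pm$ that keep the label at $a_0$ in $[-\frac12,\frac12]$. The maps $K_t$ of these letters contract $[-2,2]$ into itself. Fix $q'$ large and decrease $\rho_0$, independently of $T$, so that their composition sends $[-2,2]$ into the $\rho_1$-neighbourhood of $v_T^*$.

Let $w_{T+q'}(a)$ be the label of the leaf of $\Gamma_{T+q'}$ that meets $\Sigma_a$. Define
$$w_t(a)=K_t(w_{t+1}(a),a),\qquad W=w_0-y_0.$$
Pulling back the intersection point gives the first assertion of the proposition.

For $|a-a_0|_\infty\le\rho_0$, the sequence $(w_t(a))$ satisfies (7), so it is tame. Lemma 2(b) bounds the derivatives of $w_{T+q'}$, and those of $K_t$ along the sequence. The derivative $\partial_a^lw_t$ equals $\partial_vK_t\,\partial_a^lw_{t+1}$ plus terms involving lower derivatives of $w_{t+1}$. By (7) and induction on $l$, the $w_t$ are bounded in $C^{D+1}$ on this set of parameters, uniformly in $t$ and $T$.

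For $t\le T$ and $l\le D$, put $d_t^l=\partial_a^l(w_t-y_t)(a_0)$. These quantities are bounded. Lemma 2(b) also applies on the segments between $v_t^*$ and $w_t(a_0)$. Subtracting the chain rules for $w_t$ and $y_t$ therefore gives, for $l\ge1$,
$$d_t^l=\partial_vK_t(v^*_{t+1},a_0)\,d_{t+1}^l+O\Big(\sum_{j<l}|d_{t+1}^j|\Big).$$
Since $d_t^0=O(\vartheta^{T-t})$, induction gives $d_t^l=O\big((1+T-t)^l\vartheta^{T-t}\big)$. For $T$ large, the $D$-jet of $W$ at $a_0$ thus has norm at most $\rho^{D+1}$. Taylor's formula and the uniform $C^{D+1}$ bound give the second assertion. ∎

## 5. Connections and the proof of (A)

Let $\hat M$ be the bundle of ordered splittings $T_pM=L_1\oplus\dots\oplus L_m$ into lines. Each $f_a$ acts on $\hat M$.

Let $X$ be $P$ or $Q$, with eigenvalues $\lambda_1>\dots>\lambda_m$ and eigenlines $\Lambda_1,\dots,\Lambda_m$. For a permutation $w$, the point $\hat X_w=(X,\Lambda_{w(1)},\dots,\Lambda_{w(m)})$ is a hyperbolic fixed point in $\hat M$. Its multipliers are the $\lambda_i$ and the ratios $\lambda_i/\lambda_j$ with $i\ne j$.

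A *cell* is a product $J\subset I$ of nondegenerate closed intervals. A *connection from $X$ to $Y$ of type $w$ over $J$* is a smooth family $(\hat z_t(a))_{t\in\mathbb Z}$, $a\in J$, of orbits in $\hat M$ such that:

* it lies over non-fixed orbits $(z_t(a))$ in $M$;
* uniformly in $a$, it tends to $\hat X_{\rm id}$ as $t\to-\infty$ and to $\hat Y_w$ as $t\to+\infty$.

By the stable manifold theorem with parameters, the convergence is exponential in every $C^l(J)$. Connections are *disjoint* if their *traces* $\{(a,z_t(a))\}\subset I\times M$ are disjoint.

Along $W^u(X)$, let $F_j^-$ be the field of $j$-planes whose backward iterates tend to $\Lambda_1\oplus\dots\oplus\Lambda_j$. Along $W^s(Y)$, let $F_j^+$ be the field of $(m-j+1)$-planes whose forward iterates tend to $\Lambda_j\oplus\dots\oplus\Lambda_m$. Their graphs are unstable and stable manifolds in Grassmann bundles, so they are smooth, jointly with $a$.

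A line contained in $F_j^-$ but not in $F^-_{j-1}$ tends backward to $\Lambda_j$. A line contained in $F_j^+$ but not in $F^+_{j+1}$ tends forward to $\Lambda_j$.

**Lemma 6.** *Let $f$ be nondegenerate and let $N,D$ be given. After an arbitrarily $C^D$-small smooth perturbation, there are finitely many cells whose relative interiors cover $I$, each carrying $N$ connections from $P$ to $Q$ of type $\rm id$. All these connections are disjoint and pass through $V_{\mathsf e'}$.*

*Proof.* Assign $N$ different $\mathsf e'$-discs to each class in $(\mathbb Z/2)^k$, using $2^kN$ discs in all. Take $\rho$ small with $1/\rho\in\mathbb N$. For each $a_0\in I\cap\rho\mathbb Z^k$, apply Proposition 5 to the discs assigned to the class of $a_0/\rho$.

Let $\varphi$ be a bump function supported in $(-1,1)^k$ and equal to $1$ on $[-\frac23,\frac23]^k$. The functions $\varphi((a-a_0)/\rho)\,W(a)$ have $C^D$ norm $O(\rho)$. Those belonging to one disc have disjoint supports. Translate each disc by the sum of its functions.

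Only the branch $\mathsf e'$ changes, and the words do not use it. Over the cell $I\cap(a_0+[-\frac23\rho,\frac23\rho]^k)$ we therefore obtain $N$ smooth families of orbits from $P$ to $Q$. Families over overlapping cells have different past itineraries, so all the traces are disjoint.

These orbits stay in the boxes $V_i$. Invariance of the cones gives $F_j^-\subset\mathcal C_j$ and $F^+_{j+1}\cap\mathcal C_j=0$. Hence the lines $L_j=F_j^-\cap F_j^+$ define connections of type $\rm id$. ∎

**Lemma 7.** *For each $1\le j<m$, every smooth family in $\mathcal U$ has infinitely many connections from $Q$ to $P$ over $I$ whose type is the transposition $(j\ \,j{+}1)$. They are all disjoint and avoid $V_{\mathsf e'}$.*

*Proof.* In the model, the flags along the local manifolds $W^u(Q)$ and $W^s(P)$ are the coordinate flags. Near $q_j$ the two manifolds are $\{\xi_{>u+1}=0\}$ and $\{\bar\xi_{\le u}=0\}$. By (1) they meet transversally, along a curve parametrized by $\xi_*$.

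On this curve, $F_i^-\cap F^+_{i+1}\ne0$ exactly when the leading principal $i\times i$ minor of $\partial\bar\xi/\partial\xi$ vanishes. For $i\ne j$ this minor is nonzero near $q_j$. For $i=j$ it equals $\xi_*$ or $2\xi_*$, so it has a simple zero.

This configuration persists under $C^1$-small changes of the two manifolds and their flags. So it is present for every $f_a\in\mathcal U$, and the zero is smooth in $a$. At the zero put
$$L_j=F_j^-\cap F^+_{j+1},\qquad L_i=F_i^-\cap F_i^+\quad(i\ne j,j+1).$$
Let $L_{j+1}$ be the orthogonal complement of $L_j$ in the plane $F^-_{j+1}\cap F_j^+$. This is a connection of the required type.

The homoclinic orbit of $P$ with itinerary $\cdots\mathsf{pp\,r\,pp}\cdots$ is transverse. Along it $F_i^-\cap F^+_{i+1}=0$ for all $i$, by the cones. So the inclination lemma applies in the Grassmann bundles. It shows that the pieces of $W^s(P)$ with future itinerary $\mathsf p^n\mathsf{r\,pp}\cdots$, together with their flags, converge in $C^1$ to the local stable manifold, uniformly in $a$. Each large $n$ thus gives another connection. The itineraries show that they are disjoint and avoid $V_{\mathsf e'}$. ∎

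We will modify $f$ near graphs $\{(a,z_t(a)):a\in J\}$, for fixed $t$. Given finitely many disjoint connections, such a graph is at positive distance from the saddles and from the rest of the traces.

To *insert* a polynomial map near the graph means the following. We extend its coefficients beyond $J$ by a continuous linear extension operator. We multiply its difference from the identity by a fixed cutoff function, supported near the graph and equal to $1$ on a smaller neighbourhood. We then compose $f$ on the left with the result. If the polynomial map tends to the identity in $C^\infty(J)$, the new family tends to $f$ in $C^\infty$.

**Lemma 8.** *Let $\hat z^1,\dots,\hat z^N$ be disjoint connections over $J$, of types $w_1,\dots,w_N$, each ending at the saddle where the next begins. There are smooth families $f^{(n)}\to f$ in $C^\infty$, equal to $f$ near the saddles and near any prescribed finite set of further disjoint connections, with the following property.*

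*(a) The family $f^{(n)}$ has a connection over $J$ of type $w_N\cdots w_1$, from the first saddle to the last, disjoint from the prescribed ones.*

*(b) If $\hat z^N$ ends where $\hat z^1$ begins, one can instead obtain a periodic orbit made of segments $(\hat z_t^{i,n})_{|t|\le n}$, $i\in\mathbb Z/N$. For some $\vartheta<1$ they satisfy*
$$\hat z^{i,n}_0=\hat z^i_0,\qquad\|\hat z_t^{i,n}-\hat z_t^i\|_{C^l(J)}\le C_l\vartheta^n,\qquad z_n^{i,n}=z_{-n}^{i+1,n}.$$
*Line $j$ of $\hat z_n^{i,n}$ is line $w_i(j)$ of $\hat z_{-n}^{i+1,n}$.*

*Proof.* Permuting the lines commutes with the dynamics. So at each junction we may assume that $\hat z^i$ arrives at the fixed point of $\hat M$ from which $\hat z^{i+1}$ leaves. Fix $t_0$ large. The sequence
$$\hat z^i_{t_0},\dots,\hat z^i_{n-1},\ \hat z^{i+1}_{-n},\dots,\hat z^{i+1}_{-t_0}$$
stays near this hyperbolic fixed point. It is an orbit except for one jump, of size $O(\vartheta^n)$ in every $C^l(J)$.

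Look for a correction whose stable component vanishes at the start and whose unstable component vanishes at the end. Solve the orbit equation forward for the stable components and backward for the unstable ones. This is a fixed point problem for a contraction in the supremum norm, whose derivatives of each order are bounded independently of $n$. Its solution is therefore $O(\vartheta^n)$ in every $C^l(J)$.

Near $z^i_{t_0}$, insert an affine map close to the identity that takes $\hat z^i_{t_0}$ to the start of the corrected segment. Near $z^{i+1}_{-t_0}$, insert one that takes the end of the segment to $\hat z^{i+1}_{-t_0}$. For large $n$ the orbit meets these modifications only at the intended times. Doing this at each junction proves (a) and (b). The new orbit in (a) shares its past with $z^1$, so it is disjoint from the prescribed connections. ∎

**Proposition 9.** *Let $X\in\{P,Q\}$, let $w\ne\rm id$ be a permutation, and let $N,D$ be given. Every smooth family in $\mathcal U$ is a $C^D$ limit of smooth families with the following property. Finitely many cells have relative interiors covering $I$, each carries $N$ connections from $X$ to $X$ of type $w$, and all these connections are disjoint.*

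*Proof.* Write $w$ as a product of $p$ adjacent transpositions. Apply Lemma 3, and then Lemma 6 with $Np$ in place of $N$. Lemma 7 supplies as many further disjoint connections from $Q$ to $P$ as we need. Join connections of the two kinds alternately by Lemma 8(a), one chain after another. ∎

**Proof of (A).** Since $m\ge3$, we have $c\le m-2$. Use the model with $u=c$. Apply Proposition 9 with $X=P$ and a permutation exchanging $\{1,\dots,c\}$ with $\{c+1,\dots,2c\}$. Along each resulting homoclinic orbit, $TW^u(P)=L_1\oplus\dots\oplus L_c$. These lines tend forward to stable eigenlines, so they lie in $TW^s(P)$. The tangency therefore has codimension exactly $c$ over the whole cell. ∎

## 6. Renormalization

Put $\nu=m-1$. Let $\mathcal S$ be the semigroup generated by the maps of $\mathbb R^\nu$
$$S_{\ell,b}(X)=\big(\ell(X)+bX_\nu^2,\ X_1,\dots,X_{\nu-1}\big),\qquad\ell\text{ affine},\quad b\ne0.$$
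We use the model with $u=m-2$. By the choice of $A'$, the eigenvalues of $Q$ satisfy, throughout $\mathcal U$,
$$\lambda_\nu>1>\lambda_m,\qquad\Pi\lambda_m<1<\Pi^2\lambda_m,\qquad\text{where }\Pi=\lambda_1\cdots\lambda_\nu.\tag{8}$$

**Proposition 10.** *Let $g\in\mathcal S$, let $l\le r$ be finite and let $\varepsilon>0$. The families for which every $f_a$ $(l,\varepsilon)$-realizes $g$ at $Q_a$ form an open dense subset of $\mathscr U$.*

*Proof.* Openness follows from compactness of $I$. For density, write $g=S_N\circ\dots\circ S_1$ with $S_i=S_{\ell_i,b_i}$. By Proposition 9 we may assume that $I$ is covered by cells $J$, each with $(k+1)N$ connections from $Q$ to $Q$ of the cyclic type $1\mapsto2\mapsto\dots\mapsto m\mapsto1$. All these connections are disjoint.

**Step 1: nonzero curvature.** Consider one connection. Give its line $m$ the number $0$, and put $\lambda_0=\lambda_m$. Choose vectors $e_0(0),\dots,e_\nu(0)$ spanning the lines at $z_0$, smoothly in $a$. Let $e_j(t)$ be their iterates and $e_j^*(t)$ the dual basis. Exponential convergence in $\hat M$ gives
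$$|e_j(t)|\asymp\lambda_{j+1}^t\quad(t\ge0),\qquad|e_j(t)|\asymp\lambda_j^t\quad(t\le0).\tag{9}$$
The normalized bases stay in a compact set of bases. Define the *curvature*
$$\kappa(a)=\sum_{t\in\mathbb Z}\kappa_t(a),\qquad\kappa_t=\tfrac12\,e_0^*(t+1)\,D^2f_a(z_t)\big(e_\nu(t),e_\nu(t)\big).$$
The terms are $O((\lambda_m^2/\lambda_1)^t)$ for $t\ge0$ and $O((\lambda_m/\lambda_\nu^2)^{|t|})$ for $t<0$. Each derivative in $a$ costs a factor $O(1+|t|)$. So $\kappa$ is smooth.

Inserting the map $p\mapsto p+\theta\,\big(e_\nu^*(0)(p-z_0)\big)^2e_0(0)$ near $z_0$ preserves the connection and adds the constant $\theta$ to $\kappa$. The image of a smooth map $J\to\mathbb R^{k+1}$ is a null set. We can therefore choose arbitrarily small constants so that no $k+1$ of the curvatures over $J$ vanish at the same parameter.

Divide the connections over $J$ into $k+1$ groups of $N$. Then $J$ is covered by compact sets $J'$, one for each group, on which no curvature of that group vanishes. The modifications below for one group are supported away from the closures of the traces of all other groups. It is therefore enough to treat one group $\hat z^1,\dots,\hat z^N$, with curvatures $\kappa^i$, for $a\in J'$.

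**Step 2: scales.** Close the group into a periodic orbit by Lemma 8(b). Let $e_j^i(t)$, $|t|\le n$, now denote the iterates of $e^i_j(0)$ along its $i$-th segment. They satisfy (9) uniformly in $n$. With the convention $e_m=e_0$, define $\mu^i_j$ for $1\le j\le m$ by
$$e^i_{j-1}(n)=\mu_j^i\,e_j^{i+1}(-n).$$
Then $|\mu_j^i|\asymp\lambda_j^{2n}$. Also $\log|\mu^i_j|$ is a sum of $O(n)$ functions whose derivatives in $a$ of each order are bounded.

On a neighbourhood of $J'$ in $J$, define nonzero scales $r_0^i,\dots,r_\nu^i$ by
$$r_j^{i+1}=\mu_j^ir_{j-1}^i\quad(1\le j\le\nu),\qquad\kappa^i\,(r_\nu^i)^2=b_i\,r_0^i.\tag{10}$$
To solve these equations, give $r_0^i$ the sign of $\kappa^i/b_i$. What remains is the linear system
$$2\log|r_0^{i-\nu}|-\log|r_0^i|=\log|b_i/\kappa^i|-2\log|\mu_\nu^{i-1}\cdots\mu_1^{i-\nu}|,\qquad i\in\mathbb Z/N.$$
Its matrix is twice a permutation matrix minus the identity. It is invertible and fixes constant vectors.

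Put $\pi_j=(\lambda_1\cdots\lambda_j)^{2n}$ and $\pi_0=1$. It follows that
$$|r_j^i|\asymp\pi_j/\pi_\nu^2,$$
and that each derivative in $a$ of $\log|r_j^i|$ is $O(n)$. Hence $r_0^i$ and the ratios $r_0^i/r_j^i$, $j\ge1$, tend to zero with all their derivatives in $a$.

**Step 3: the limit along a segment.** Use the affine charts
$$\psi_t^i(X_0,\dots,X_\nu)=z_t^{i,n}+\sum_jX_j\,r_j^i\,e_j^i(t).$$
The $j$-th axis has length comparable to $\varrho_j(t)$, where
$$\varrho_j(t)=\pi_j\pi_\nu^{-2}\lambda_{j+1}^t\quad(t\ge0),\qquad \varrho_j(t)=\pi_j\pi_\nu^{-2}\lambda_j^t\quad(t\le0).$$
Put $\Omega(t)=\max_j\varrho_j(t)^2/\min_j\varrho_j(t)$. Then $\Omega(0)=1$. The numbers $\pi_\nu^2\varrho_j(\pm n)$ are
$$\sqrt{\pi_{j-1}\pi_j}\quad(1\le j\le\nu),\qquad\pi_\nu\lambda_m^n,\qquad\lambda_m^{-n}.$$
By (8) they lie in $[1,\pi_\nu e^{-\gamma n}]$ for some $\gamma>0$. Thus $\Omega(\pm n)\le e^{-2\gamma n}$. The function $\log\Omega$ is convex on $[-n,0]$ and on $[0,n]$, so
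$$\Omega(t)\le e^{-2\gamma|t|}\qquad(|t|\le n).$$
Similarly $\varrho_j(t)\le1/\pi_\nu$, which tends to zero.

Write $(\psi^i_{t+1})^{-1}f^{(n)}_a\psi_t^i=\mathrm{id}+R_t$. The map $R_t$ and its first derivative vanish at $0$. By Taylor's formula, on any fixed ball,
$$\|R_t\|_{C^l}=O(\Omega(t))=O(e^{-2\gamma|t|}),\tag{11}$$
uniformly in $n$ and $a\in J'$. The same holds for every order of differentiation.

As $n\to\infty$, we have $r^i_j/r^i_\nu\to0$ for $j<\nu$ and $(r^i_\nu)^2/r^i_j\to0$ for $j>0$. So for fixed $t$, by (10), the map $\mathrm{id}+R_t$ converges to the shear
$$X_0\mapsto X_0+b_i\frac{\kappa^i_t}{\kappa^i}X_\nu^2,$$
which fixes the other coordinates. The coefficients of such shears add under composition. By (11), the times with $|t|$ large contribute uniformly little. Hence the passage from time $-n$ to time $n$ converges to the shear $X_0\mapsto X_0+b_iX_\nu^2$.

**Step 4: the return map.** Write $X=(X_1,\dots,X_\nu)$. Near $z_0^i$, insert the affine map that reads $X_0\mapsto X_0+\ell_i(X)$ in the chart $\psi_0^i$. Cut it off in $a$ by a fixed function that equals $1$ on $J'$ and is supported where the scales are defined.

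In the original coordinates, the coefficients of its difference from the identity are combinations of $r_0^i$ and the $r_0^i/r_j^i$, $j\geq1$, with fixed smooth factors. By Step 2 this perturbation tends to zero in $C^\infty$.

By (10), the change from the chart $\psi_n^i$ to the chart $\psi_{-n}^{i+1}$ is
$$(X_0,\dots,X_\nu)\mapsto(\epsilon_nX_\nu,X_0,\dots,X_{\nu-1}),\qquad|\epsilon_n|=\Big|\frac{\mu_m^ir_\nu^i}{r_0^{i+1}}\Big|\asymp(\Pi\lambda_m)^{2n}\to0.$$
So the passage from $\psi^i_{-n}$ to $\psi^{i+1}_{-n}$ converges to
$$(X_0,X)\mapsto\big(0,\ S_i(X)+(X_0,0,\dots,0)\big).$$
The convergence is in $C^l$ on every ball, uniformly on $J'$.

Let $T=2nN$. In the chart $\psi^1_{-n}$, the $T$-th iterate converges to a polynomial map $(X_0,X)\mapsto(0,\tilde g(X_0,X))$ with $\tilde g(0,\cdot)=g$. Put $\psi(X,Z)=\psi^1_{-n}(\theta Z,X)$, with $\theta>0$ small and then $n$ large. This gives the required approximation.

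The set $\psi(\mathbb B)$ shrinks to $Q_a$. The orbit of each of its points follows the periodic orbit within $o(1)$ up to time $2T$. During this time it is near $z_0^1$ exactly at the times $n$ and $T+n$. Hence $\psi(\mathbb B)$ does not contain $Q_a$ and is disjoint from its first $T-1$ iterates. ∎

## 7. Proofs of (B) and (C)

**Lemma 11.** *For $\nu\ge2$, every orientation-preserving smooth embedding $\mathbb D\to\mathbb R^\nu$ is a $C^\infty$ limit of elements of $\mathcal S$.*

*Proof.* Let $\bar{\mathcal S}$ be the closure of $\mathcal S$ for $C^\infty$ convergence on compact sets. It is a semigroup containing the maps $S_{\ell,0}$. In particular it contains the cyclic permutation of the coordinates, and so also its inverse. Hence it contains every map that replaces one coordinate $X_j$ by $\ell(X)+bX_j^2$, and therefore all invertible affine maps.

Let $\mathfrak L$ be the set of polynomial vector fields $V$ such that, on every ball and in every $C^l$ norm, the distance from $\mathrm{id}+tV$ to $\bar{\mathcal S}$ is $o(t)$ as $t\to0$. This is a vector space invariant under affine conjugation.

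By Euler's scheme, elements of $\mathcal S$ approximate the flow maps of any $V\in\mathfrak L$ on compact subsets of their domains. The commutator of the time-$\sqrt t$ maps of $V$ and $V'$ is $\mathrm{id}+t[V,V']+O(t^{3/2})$ on each ball. So $\mathfrak L$ is a Lie algebra.

It contains the affine fields and $X_1^2\partial_1$. For each $p\ge1$, the linear conjugates of $X_1^p\partial_1$ span all homogeneous fields of degree $p$. Indeed, up to scalars they are the fields $\phi(X)^p\,\mathbf v$, where $\phi$ is a linear form and $\mathbf v$ a vector with $\phi(\mathbf v)\ne0$. Thus $\mathfrak L$ contains all quadratic fields. The identities
$$[X_1^2\partial_1,\,X_1^p\partial_2]=pX_1^{p+1}\partial_2,\qquad[X_1^2\partial_1,\,X_1^pX_2\partial_2]=pX_1^{p+1}X_2\partial_2,$$
$$[X_1^p\partial_2,\,X_2\partial_1]=X_1^p\partial_1-pX_1^{p-1}X_2\partial_2$$
show that it contains every $X_1^p\partial_1$. So it contains every polynomial field.

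An orientation-preserving embedding of $\mathbb D$ is the restriction of the time-one map of a smooth time-dependent vector field. Approximate this field, on a large ball, by fields that are polynomial in $X$ and piecewise constant in time. The lemma follows. ∎

**Proof of (B).** Intersect the open dense sets of Proposition 10 over all finite $l\le r$, all rational $\varepsilon>0$, and all products $g$ of generators with rational coefficients. The result is residual in $\mathscr U$. By Lemma 11, every map of a family in this set is $(m-1)$-universal at $Q_a$. ∎

**Proof of (C).** Since $j\le m-2$, the torus $\mathbb T^j$ embeds in the interior of $\mathbb D$; for $j=0$ it is a point. Take a compactly supported function equal to the squared distance to the torus near the torus. Let $g$ be the time-one map of its negative gradient.

The map $(X,Z)\mapsto(g(X),0)$ fixes $\mathbb T^j\times\{0\}$ pointwise and contracts all normal directions. So every sufficiently $C^1$-close $C^r$ map has a nearby $l$-normally hyperbolic attracting invariant torus of class $C^l$ [HPS]. The graph transform proving this needs invertibility only along the torus, so the rank drop in $Z$ is harmless.

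By (B), every punctured neighbourhood of $Q_a$ therefore contains such a periodic torus of $f_a$. The orbits of finitely many of these tori form a compact invariant set that does not contain $Q_a$. We choose the next torus in a neighbourhood of $Q_a$ that misses this set. This gives infinitely many tori with pairwise disjoint orbits. ∎
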